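\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\usepackage{enumitem}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{ques}[prop]{Question}
\newtheorem{lem}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{\it Remark}
\newtheorem{emp}[prop]{}

\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\ddb}{i\partial\bar\partial}

\begin{document}

\title{The Kobayashi--Eisenman volume of surfaces of general type}
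\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the total Kobayashi--Eisenman volume of a minimal surface of general type lies between two absolute positive multiples of $K^2$. We also show that this fails for non-minimal surfaces, and that Yau's meromorphic volume is comparable to the canonical volume on every projective surface.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bB\subset\bC^n$ be the unit ball, and let $\beta$ be the volume form of the K\"ahler metric $-\ddb\log(1-|z|^2)$. The \emph{Kobayashi--Eisenman form} of an $n$-dimensional complex manifold $X$ is given by
\[
\Psi_X(x):=\inf\{f_*\beta(0)\mid f:\bB\to X\textrm{ holomorphic},\ f(0)=x,\ df(0)\textrm{ invertible}\}.
\]
It is upper semicontinuous, it decreases under holomorphic maps, and $\Psi_{\bB}=\beta$ (see \cite{eis70} and \cite[Chapter 7]{kob98}). We call $\Vol(X):=\int_X\Psi_X$ the \emph{Kobayashi--Eisenman volume} of $X$. By theorems of Griffiths and Kobayashi--Ochiai, $\Psi_X$ is generically positive when $X$ is of general type. Kobayashi predicted the converse.

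\begin{conj}[Kobayashi]\label{kobconj}
If a projective manifold $X$ is not of general type, then $\Psi_X$ vanishes on a dense Zariski open set.
\end{conj}

Green--Griffiths \cite{gg79} and Mori--Mukai \cite{mm83} proved Conjecture \ref{kobconj} for surfaces. Voisin \cite{voi04} established many cases of its analogue for a modified form, and counterexamples in large dimension appear in the recent preprint \cite{oka26}.

For a surface, then, $\Vol(X)$ vanishes exactly when the canonical volume $\vol(K_X)$ does. For curves much more is true, since the two numbers are proportional by uniformization and the Gauss--Bonnet formula. In higher dimension, the Schwarz lemma bounds $\Psi_X$ from below by the K\"ahler--Einstein volume form, and Demailly, Lempert and Shiffman \cite[Section 1]{dls94} asked when the two forms agree. The ratio $\Vol(X)/K_X^2$ is not constant even for surfaces: it is $2\pi^2/9$ for ball quotients and $\pi^2/2$ for products of hyperbolic curves. This leads to the following quantitative form of Conjecture \ref{kobconj}.

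\begin{ques}\label{question}
Is there a constant $C_n$ such that $\Vol(X)\leq C_nK_X^n$ for every projective $n$-fold $X$ with nef canonical bundle?
\end{ques}

We have not found Question \ref{question} in print in this form, and we know of no earlier upper bound for $\Vol(X)$ in terms of Chern numbers that applies to all minimal surfaces of general type. Such a bound is an existence statement. It requires large holomorphic balls through most points of a surface which may be simply connected and may contain no entire curve.

Our main theorem answers Question \ref{question} for $n=2$.

\begin{thm}\label{main}
There is an absolute constant $C$ such that every minimal surface $X$ of general type satisfies
\[
\frac{2\pi^2}{9}K_X^2\leq \Vol(X)\leq C K_X^2 .
\]
\end{thm}

The first inequality is classical, and the second one is new. It follows that $\Vol(X)$ is comparable to the Euler number $c_2(X)$. Hence the homotopy type of $X$ determines $\Vol(X)$ up to an absolute factor.

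Yau \cite{yau75} introduced a birationally invariant form $\widetilde\Psi_X\leq\Psi_X$ by allowing all meromorphic maps $f:\bB\dashrightarrow X$ that are holomorphic near $0$. Let $\widetilde{\Vol}(X)$ be its integral. The next theorem describes what happens when minimality is dropped.

\begin{thm}\label{main2}
Let $X$ be a smooth projective surface.
\begin{enumerate}[label=(\alph*)]
\item With $C$ as in Theorem \ref{main}, we have
\[
\frac{2\pi^2}{9}\vol(K_X)\leq \widetilde{\Vol}(X)\leq C\,\vol(K_X).
\]
\item If $X$ is Kobayashi hyperbolic, then $\Vol(X')$ is unbounded as $X'$ ranges over the blow-ups of $X$ at finite sets.
\end{enumerate}
\end{thm}

We prove the upper bound in three steps, using the K\"ahler--Einstein metric of the canonical model. In step 1, we use the $\varepsilon$-regularity theorem of Cheeger and Tian \cite{ct06} to find a set $P$ of $O(K_X^2)$ points such that $\Psi_X$ is $O(1+d(\cdot,P)^{-4})$ times the Riemannian volume form. This bound is not integrable, since each dyadic annulus around a point of $P$ may contribute a definite amount. In step 2, we show that the curvature decays geometrically along any long chain of annuli on which the volume grows as in a cone, and that all the other annuli together contribute $O(K_X^2)$. In step 3, we improve the bound on the long chains. A point $x$ at distance $t$ from $P$ lies near the boundary of an almost flat ball of much larger radius $Lt$, which is centered farther out on the geodesic through $x$ and misses $P$. At such a point the form $\Psi$ of the ball has size $L^{-1}t^{-4}$, and the factor $L^{-1}$ makes the sum converge.
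\smallskip

\emph{Historical remark.} The closest result we know is due to Song \cite{son21}, who proved that a Riemannian invariant of Einstein $4$-manifolds, the essential minimal volume, is comparable to the Euler number. Counting scales by means of volume monotonicity is a central device in the work of Cheeger and Naber \cite{cn15}. Curvature decay through a refined Kato inequality goes back to Bando--Kasue--Nakajima \cite{bkn89} and Bando \cite{ban90}, who treat non-collapsed ends and necks. Since we have no lower bound for the volumes of balls, we prove a version that allows collapsing.
\medskip

Section \ref{hormander} contains the local estimates for $\Psi$. Section \ref{decay} constructs the set $P$ and proves the decay estimate (Lemma \ref{threeannuli}). In Section \ref{scales} we count scales and bound the Kobayashi--Eisenman volume of a K\"ahler--Einstein orbifold by its curvature energy (Proposition \ref{energybound}). Theorems \ref{main} and \ref{main2} are deduced in Section \ref{proofs}, together with an application to open surfaces such as complements of plane curves (Theorem \ref{open}).

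\subsection*{Notation}
From now on $n=2$, and $\bB_r$ is the ball of radius $r$ in $\bC^2$. The metric defining $\beta$ satisfies $\Ric=-3g$. On a Riemannian manifold or orbifold, $B(x,r)$ is an open metric ball, $dV$ is the volume form, $|A|$ is the volume of a set $A$, and $\Delta=\mathrm{div}\,\mathrm{grad}$. The letters $c$ and $C$ denote positive absolute constants that may change from line to line. Dependence on a parameter is shown by a subscript.

\section{H\"ormander's method}\label{hormander}

We begin with the classical Schwarz lemma for volume forms, in a version that allows an exceptional set.

\begin{lem}\label{schwarz}
Let $(N,\omega)$ be a K\"ahler surface with $\Ric=-3g$. Let $Z\subset\bB$ be a closed analytic subset with $0\notin Z$, and let $f:\bB\setminus Z\to N$ be holomorphic. If $f^*dV$ is bounded near each point of $Z$, then $f^*dV\leq\beta$ at $0$.
\end{lem}

\begin{proof}
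We may assume that $df(0)$ is invertible. Choose a holomorphic function $h$ on $\bB$ with $h|_Z=0$ and $h(0)=1$. For $r<1$, let $\omega_r$ and $\beta_r$ be the K\"ahler and volume forms of $\bB$ transported to $\bB_r$. For $\epsilon>0$, the function
\[
w:=\log(f^*dV/\beta_r)+\epsilon\log|h|^2
\]
tends to $-\infty$ along $\partial\bB_r$, along $\{h=0\}$ and along the critical set of $f$. So it attains its maximum at a point where it is smooth. There $\ddb w=3(f^*\omega-\omega_r)\leq0$, and thus $f^*dV\leq\beta_r$ at that point. Hence $w(0)\leq\epsilon\sup_{\bB_r}\log|h|^2$. Let $\epsilon\to0$ and then $r\to1$.
\end{proof}

We will use two standard local estimates. Suppose that $r\leq 1$ and that $B(x,5r)$ has compact closure in a manifold of dimension at most $5$ with $\Ric\geq-3g$. Then a non-negative subharmonic function $v$ and a harmonic function $F$ satisfy
\begin{equation}\label{elliptic}
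v(x)\leq\frac{C}{|B(x,r)|}\int_{B(x,r)}v\,dV,\qquad |dF(x)|\leq\frac Cr\sup_{B(x,r)}|F|.
\end{equation}
These are due to Li--Schoen \cite{ls84} and Cheng--Yau \cite{cy75} respectively. Neither requires a lower bound on volume.

The next lemma provides holomorphic balls. Building charts from the exponential map and $L^2$ estimates is a familiar technique (see e.g. \cite{ty90}). We need the chart to reach almost to the boundary, with only a polynomial loss.

\begin{lem}\label{bigball}
There is an absolute constant $c_0>0$ with the following property. Let $N$ be a K\"ahler surface, let $B(y,R)\subset N$ have compact closure, and let $0<\tau\leq1$. Assume that $|\Rm|\leq c_0\tau^9R^{-2}$ on $B(y,R)$. Then
\[
\Psi_N(x)\leq C\tau^{-3}R^{-4}\,dV\qquad\textrm{whenever }d(x,y)\leq(1-\tau)R.
\]
\end{lem}

\begin{proof}
Rescale so that $R=1$, and put $\kappa:=c_0\tau^9$. Identify $T_yN$ with Euclidean $\bC^2$, with coordinates $w=(w_1,w_2)$. By the Jacobi equation, the differential of $\exp_y$ at $w\in\bB$ differs by $O(\kappa)$ from radial parallel transport. Thus $\exp_y:\bB\to N$ is a local diffeomorphism if $c_0$ is small. Let $(\tilde g,\tilde J,\tilde\omega)$ be the pulled back K\"ahler structure. Since the complex structure of $N$ is parallel, both $\tilde g$ and $\tilde J$ differ from the Euclidean ones by $O(\kappa)$ in the supremum norm.

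By Hessian comparison, $\psi:=|w|^2$ satisfies $\mathrm{Hess}\,\psi\geq\tilde g$. With respect to $\tilde J$ we therefore have $\ddb\psi\geq\tilde\omega$ and $\ddb\psi+\Ric(\tilde\omega)\geq\tilde\omega/2$. The exhaustion $-\log(1-\psi)$ shows that $(\bB,\tilde J)$ is Stein. H\"ormander's estimate with weight $e^{-\psi}$ (see \cite[VIII.6]{dem}) gives $v=(v_1,v_2)$ with
\[
\bar\partial v_i=\bar\partial w_i,\qquad \|v\|_{L^2}\leq C\|\bar\partial w\|_{L^2}\leq C\kappa .
\]
The map $F:=w-v$ is $\tilde J$-holomorphic, hence harmonic, and $\|F\|_{L^2}\leq C$. Applying \eqref{elliptic} to $|F|^2$ and to $F$ on balls of radius $c\tau$, we get $|F|\leq C\tau^{-2}$ on $\bB_{1-\tau/16}$ and $|dF|\leq C\tau^{-3}$ on $\bB_{1-\tau/8}$. So $v$ is $C\tau^{-3}$-Lipschitz on the latter ball. If $|v|\geq\tau/8$ at a point of $\overline{\bB}_{1-\tau/4}$, then $|v|\geq\tau/16$ on a ball of radius $c\tau^4$, which gives $\|v\|_{L^2}\geq c\tau^9$. This is impossible for small $c_0$. Hence
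\begin{equation}\label{close}
|F(w)-w|<\tau/8\qquad\textrm{on }\overline{\bB}_{1-\tau/4}.
\end{equation}

Put $\bB':=\bB_{1-\tau/2}$ and $\Omega:=\bB_{1-\tau/4}\cap F^{-1}(\bB')$. By \eqref{close}, the map $F:\Omega\to\bB'$ is proper of degree one. Its fibers are compact analytic subsets of a Stein manifold, so they are finite, and each point of a fiber has positive local degree. Thus $F:\Omega\to\bB'$ is bijective, hence biholomorphic.

Write $x=\exp_y(w^0)$ with $|w^0|\leq1-\tau$. By \eqref{close} we have $|F(w^0)|<1-7\tau/8$. So $w^0\in\Omega$, and the Euclidean density of $\Psi_{\bB'}$ at $F(w^0)$ is at most $C\tau^{-3}$. Moreover $|F-F(w^0)|\leq\tau$ on $\{|w-w^0|<\tau/2\}$, so \eqref{elliptic} gives $|dF(w^0)|\leq C$. The lemma follows from the decreasing property of $\Psi$ under $\exp_y\circ F^{-1}:\bB'\to N$.
\end{proof}

\section{Curvature concentration and decay}\label{decay}

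In this section and the next, $(M,g)$ is a connected complete K\"ahler orbifold of complex dimension $2$ with $\Ric=-3g$. We assume that its singular set $S$ is finite, that its volume is finite and that its curvature is bounded. No constant will depend on the size of this curvature bound. Put $M^\circ:=M\setminus S$. With $W$ the anti-self-dual Weyl tensor, define
\[
u:=(1+|W|^2)^{1/4},\qquad \cE:=\int_Mu^4\,dV+\#S .
\]
The self-dual Weyl tensor of a K\"ahler surface has norm determined by the scalar curvature. Hence $cu^2\leq|\Rm|\leq Cu^2$.

We recall some comparison geometry (see \cite{bor93} for orbifolds). A minimizing geodesic has no point of $S$ in its interior, and the Bishop--Gromov inequality holds on $M$. Fix $p\in M$, possibly singular. For a unit direction $\xi$ at $p$, let $\gamma_\xi$ be the corresponding geodesic, and let $\ell(\xi)\in(0,\infty]$ be the time up to which it is minimizing. The points $\gamma_\xi(t)$ with $0<t<\ell(\xi)$ form a set of full measure, on which
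\[
dV=j(t,\xi)\sinh^3t\,dt\,d\xi .
\]
We set $j(t,\xi)=0$ for $t\geq\ell(\xi)$. By Bishop's theorem, $0\leq j\leq1$ and $j$ is non-increasing in $t$. So the function
\[
a(p,t):=\int j(t,\xi)\,d\xi\in[0,2\pi^2]
\]
is non-increasing in $t$. For $t\leq t'\leq5$ we get
\begin{equation}\label{volumes}
|B(p,t)|\geq c\,a(p,t)\,t^4,\qquad |B(p,t')\setminus B(p,t)|\leq C\,a(p,t)\,t'^{\,4}.
\end{equation}

\begin{lem}\label{subsolution}
\begin{enumerate}[label=(\alph*)]
\item We have $\Delta u\geq-Cu^3$ on $M^\circ$.
\item Let $r\leq1$ and $B(x,10r)\subset M^\circ$. If $u\leq A/r$ on $B(x,10r)$, then
\[
u(x)\leq\frac{C_A}{|B(x,r)|}\int_{B(x,r)}u\,dV .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put $f:=u^4$. On an Einstein $4$-manifold of scalar curvature $-12$, Derdzi\'nski's Weitzenb\"ock formula and the refined Kato inequality read
\[
\Delta|W|^2=2|\nabla W|^2-12|W|^2-36\det W,\qquad \big|\nabla|W|^2\big|^2\leq\tfrac{12}{5}|W|^2|\nabla W|^2
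\]
(see \cite[Section 3]{gl99}, with the orientation reversed). Therefore
\[
4f^{3/4}\Delta u=\Delta f-\frac{3|\nabla f|^2}{4f}\geq\Big(2-\frac95\Big)|\nabla W|^2-Cf^{3/2},
\]
which proves (a). In (b) we have $\Delta u\geq-b^2r^{-2}u$ with $b=CA$. Thus $u(z)\cosh(bt/r)$ is subharmonic on $B(x,10r)\times\bR$. The claim follows from \eqref{elliptic} at $(x,0)$ and volume doubling.
\end{proof}

The following theorem is the main external input.

\begin{thm}[{Cheeger--Tian \cite[Theorem 0.8]{ct06}}]\label{cheegertian}
There are absolute constants $\varepsilon>0$ and $C$ with the following property. Let $B(x,r)$, with $r\leq1$, be a ball with compact closure in an Einstein $4$-manifold whose Einstein constant lies in $[-3,3]$. If $\int_{B(x,r)}|\Rm|^2dV\leq\varepsilon$, then $|\Rm|\leq Cr^{-2}$ on $B(x,r/2)$.
\end{thm}

\begin{cor}\label{points}
There is a finite set $P\supset S$ with $\#P\leq C\cE$ such that, with $\delta(x):=\min\{1,d(x,P)\}$,
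\begin{equation}\label{crude}
u\leq C\delta^{-1}\qquad\textrm{and}\qquad\Psi_{M^\circ}\leq C\delta^{-4}dV\qquad\textrm{on }M\setminus P.
\end{equation}
\end{cor}

\begin{proof}
For $x\in M^\circ$, let $r(x)$ be the supremum of all $r\leq\min\{1,d(x,S)\}$ such that $\int_{B(x,r)}|\Rm|^2dV\leq\varepsilon$. Theorem \ref{cheegertian} gives $u(x)\leq C/r(x)$. Let $Z$ be the set where $r(x)<\min\{1,d(x,S)\}$. For $x\in Z$, the integral of $|\Rm|^2$ over the closed ball $D_x$ with center $x$ and radius $r(x)$ is at least $\varepsilon$. As the curvature is bounded, $r$ has a positive lower bound on $Z$.

We choose points $p_1,p_2,\dots$ of $Z$ successively. Call $x\in Z$ available if $D_x$ misses all the balls $D_{p_i}$ chosen so far. As long as there are available points, choose one at which $r$ is at most twice its infimum over the available points. The chosen balls are disjoint, so the process stops after at most $C\cE$ steps. Let $P$ consist of $S$ and the chosen points.

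For $x\in Z$, let $D_{p_i}$ be the first chosen ball meeting $D_x$. Then $r(p_i)\leq2r(x)$, so $d(x,P)\leq3r(x)$. It follows that $r\geq\delta/3$ on $M^\circ$, which is the first inequality. For the second, apply Lemma \ref{bigball} with $y=x$, $\tau=1$ and $R=c\,\delta(x)$.
\end{proof}

Next we prove the decay estimate. We do not need to know the topology of the annuli involved.

\begin{lem}\label{threeannuli}
There are absolute constants $m\geq3$ and $\eta_0>0$, with $m$ an integer, such that the following holds for $\Lambda:=2^m$. Let $p\in M$, $\rho:=d(p,\cdot)$, $s>0$ and $A:=\{s/\Lambda\leq\rho\leq\Lambda s\}$. Assume that
\[
A\subset M^\circ,\qquad a(p,s/\Lambda)<(1+\eta_0)\,a(p,\Lambda s),\qquad \sup_A\rho u\leq\eta_0 .
\]
Then
\[
\sup_{s/2\leq\rho\leq s}\rho u\leq\frac12\sup_A\rho u .
\]
\end{lem}

\begin{proof}
We assume $\eta_0\leq1$ and choose $m$ and $\eta_0$ at the end. Put $U:=\sup_A\rho u$ and $a:=a(p,\Lambda s)$. The hypothesis implies $a>0$, so some point has $\rho=\Lambda s$. Since $u\geq1$, we get $\Lambda s\leq\eta_0$.

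Let $0\leq\zeta\leq1$ be a smooth function supported in $[s/\Lambda,\Lambda s]$ and equal to $1$ on $[2s/\Lambda,\Lambda s/2]$, with $t|\zeta'|+t^2|\zeta''|\leq C$. Define
\[
\varphi(t):=\frac{\zeta(t)}{1+t^2/s^2}.
\]
The function $\varphi(\rho)$ is Lipschitz with compact support in $M^\circ$. We integrate by parts, first on $M^\circ$ and then along each geodesic $\gamma_\xi$:
\begin{align*}
\int\varphi(\rho)\Delta u\,dV&=-\iint\varphi'\,\partial_tu\;j\sinh^3t\,dt\,d\xi\\
&=\int u\,(\varphi''+3\varphi'\coth\rho)\,dV+\iint u\,\varphi'\sinh^3t\;d_tj\,d\xi .
\end{align*}
Here $d_tj$ is the Stieltjes measure of the monotone function $j(\cdot,\xi)$, including its jump at $\ell(\xi)$. Its total variation over $s/\Lambda<t<\Lambda s$, integrated in $\xi$, is at most $\eta_0a$. So the last term has absolute value at most $C_\Lambda\eta_0Uas$. By Lemma \ref{subsolution}(a) and \eqref{volumes}, the left side is at least $-C_\Lambda\eta_0^2Uas$. Since $|\coth t-1/t|\leq t$, replacing $\coth\rho$ by $1/\rho$ causes an error of at most $C_\Lambda Uas^3\leq C_\Lambda\eta_0Uas$. Altogether,
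\begin{equation}\label{tested}
\int u\,\chi(\rho)\,dV\leq C_\Lambda\eta_0Uas,\qquad\textrm{where }\chi:=-\varphi''-\frac{3\varphi'}{t}.
\end{equation}

On $[2s/\Lambda,\Lambda s/2]$ we have $\chi=8s^{-2}(1+t^2/s^2)^{-3}>0$. The region $\{s/\Lambda\leq\rho\leq2s/\Lambda\}$ has volume at most $Ca(s/\Lambda)^4$, and on it $|\chi|\leq C\Lambda^2s^{-2}$ and $u\leq U\Lambda/s$. The region $\{\Lambda s/2\leq\rho\leq\Lambda s\}$ has volume at most $Ca(\Lambda s)^4$, and on it $|\chi|\leq C\Lambda^{-4}s^{-2}$ and $u\leq2U/(\Lambda s)$. So each of these regions contributes at most $CUas/\Lambda$ in absolute value to \eqref{tested}. We conclude that
\[
\int_{\{s/4\leq\rho\leq2s\}}u\,dV\leq(C\Lambda^{-1}+C_\Lambda\eta_0)\,Uas^3 .
\]

Now let $s/2\leq\rho(x)\leq s$ and $r:=s/40$. The ball $B(x,10r)$ lies in $\{s/4\leq\rho\leq2s\}$, where $u\leq1/r$. By volume doubling and \eqref{volumes}, we have $|B(x,r)|\geq c|B(p,s)|\geq cas^4$. Lemma \ref{subsolution}(b) gives
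\[
\rho(x)u(x)\leq(C\Lambda^{-1}+C_\Lambda\eta_0)\,U .
\]
It suffices to choose $m$ with $C\Lambda^{-1}\leq1/4$, and then $\eta_0$ with $C_\Lambda\eta_0\leq1/4$.
\end{proof}

\section{Good and bad scales}\label{scales}

Fix $P$ as in Corollary \ref{points}, and $m,\Lambda,\eta_0$ as in Lemma \ref{threeannuli}. Put $\alpha:=1/(12m)$, and fix an absolute constant $\eta>0$ with
\[
\eta\leq\min\{\eta_0,1/2\},\qquad 1+\eta\leq2^{\alpha/2}.
\]
Write $s_k:=2^{-k}$. Choose subsets $P_0\subset P_1\subset\cdots$ of $P$ such that $P_k$ is maximal among the subsets of $P$ with mutual distances at least $s_k$. Every point of $P$ is then at distance less than $s_k$ from $P_k$. For $p\in P$, let $k(p)$ be the least $k$ with $p\in P_k$.

\begin{defn}\label{good}
A \emph{scale} is a pair $(p,k)$ with $p\in P_k$. Its \emph{weight} is $a(p,s_k)$. The scale is \emph{good} if the following conditions hold, where $\rho:=d(p,\cdot)$.
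\begin{enumerate}[label=(\alph*)]
\item We have $k>k(p)$ and $k\geq m+3$, and no $q\in P$ satisfies $s_k/(4\Lambda)\leq\rho(q)\leq4\Lambda s_k$.
\item We have $a(p,s_k/\Lambda)<(1+\eta)\,a(p,\Lambda s_k)$.
\item We have $\rho u\leq\eta$ on $\{s_k/\Lambda\leq\rho\leq\Lambda s_k\}$.
\end{enumerate}
Otherwise it is \emph{bad}. The \emph{depth} $h(p,k)$ is the minimum of $|k-k'|$ over all bad scales $(p,k')$. It is finite because $(p,k(p))$ is bad.
\end{defn}

When $M$ is collapsed we have no bound for the number of bad scales. However, their total weight is controlled.

\begin{lem}\label{badweight}
The sum of the weights of all bad scales is at most $C\cE$.
\end{lem}

\begin{proof}
Put $m':=m+3$. By the Bishop--Gromov inequality,
\begin{equation}\label{packing}
\#\{p\in P_k\mid d(p,z)\leq5\Lambda s_k\}\leq C\qquad\textrm{for all }z\in M\textrm{ and }k\geq m'.
\end{equation}
We sort the bad scales according to the condition of Definition \ref{good} that fails.
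\smallskip

\textbf{Case 1.} Condition (a) fails.

Weights are at most $2\pi^2$, so it is enough to count these scales. At most $(m'+1)\#P$ of them have $k=k(p)$ or $k<m'$. For any other one, there is $q\in P$ with $s_k/(4\Lambda)\leq d(p,q)\leq4\Lambda s_k$. Choose $q'\in P_{k+m'}$ with $d(q,q')<s_k/(8\Lambda)$. Then
\[
0<d(p,q')\leq5\Lambda s_k<s_{k-m'},
\]
so $p$ and $q'$ do not both lie in $P_{k-m'}$. Hence some $z\in\{p,q'\}$ satisfies $k-m'<k(z)\leq k+m'$, and we assign $(p,k)$ to $z$. For a given $z$ there are at most $2m'$ possible values of $k$. By \eqref{packing}, each of them allows at most $C$ values of $p$. So there are at most $C\#P$ such scales.
\smallskip

\textbf{Case 2.} Condition (a) holds and (b) fails.

By monotonicity and the failure of (b),
\[
a(p,s_k)\leq a(p,s_{k+m})\leq(1+\eta^{-1})\big(a(p,s_{k+m})-a(p,s_{k-m})\big).
\]
For fixed $p$, the differences on the right are non-negative, and their sum over all $k\geq m$ is at most $4m\pi^2$. So the total weight is at most $C\#P$.
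\smallskip

\textbf{Case 3.} Condition (a) holds and (c) fails.

There is a point $x$ with $s_k/\Lambda\leq d(p,x)\leq\Lambda s_k$ and $u(x)>\eta/(\Lambda s_k)$. Put $r:=s_k/(40\Lambda)$. By (a), every $z\in B(x,10r)$ satisfies
\begin{equation}\label{location}
s_k/(2\Lambda)\leq d(z,P)\leq d(z,p)\leq2\Lambda s_k .
\end{equation}
By \eqref{crude}, Lemma \ref{subsolution}(b) applies at $x$ with an absolute constant $A$. Together with H\"older's inequality, volume doubling and \eqref{volumes}, it gives
\[
\int_{B(x,r)}u^4\,dV\geq c\,u(x)^4|B(x,r)|\geq c\,s_k^{-4}|B(p,s_k)|\geq c\,a(p,s_k).
\]
Choose one such ball $B(x,r)$ for each scale in this case. If a point $z$ lies in the ball chosen for $(p,k)$, then \eqref{location} leaves at most $C$ possibilities for $k$, and \eqref{packing} leaves at most $C$ for $p$. So the balls have bounded overlap, and the total weight is at most $C\int_Mu^4dV$.
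\smallskip

Since $\#P\leq C\cE$, the three cases prove the lemma.
\end{proof}

\begin{lem}\label{depth}
\begin{enumerate}[label=(\alph*)]
\item If $(p,k)$ is a good scale and $\rho:=d(p,\cdot)$, then the shell $\{s_k/2\leq\rho\leq s_k\}$ lies in $M^\circ$, and on it $\rho u\leq2^{-h(p,k)/m}$.
\item We have $\sum 2^{-\alpha h(p,k)}a(p,s_k)\leq C\cE$, where the sum runs over all scales.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $p$ and write $h(k):=h(p,k)$. If $|l-k|<h(k)$, then $(p,l)$ is a good scale and $h(l)\geq h(k)-|l-k|$.

The shell in (a) misses $P\supset S$ by Definition \ref{good}(a). Let $U_k$ be the supremum of $\rho u$ on it. For a good scale, Definition \ref{good}(c) and Lemma \ref{threeannuli} give
\[
U_k\leq\eta\qquad\textrm{and}\qquad U_k\leq\tfrac12\max_{|l-k|\leq m}U_l .
\]
By induction on $i\geq0$, we get $U_k\leq2^{-i}\eta$ whenever $h(k)>im$. Taking $i=\lceil h(k)/m\rceil-1$ and using $\eta\leq1/2$ proves (a).

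For (b), let $(p,k')$ be a bad scale with $|k-k'|=h(k)$. We claim that
\[
a(p,s_k)\leq(1+\eta)^{h(k)}a(p,s_{k'}).
\]
If $k'\geq k$, this follows from monotonicity. If $k'<k$, then $(p,l)$ is good for $k'<l\leq k$. For these $l$ we have
\[
a(p,s_l)\leq a(p,s_l/\Lambda)\leq(1+\eta)\,a(p,\Lambda s_l)\leq(1+\eta)\,a(p,s_{l-1}),
\]
and the claim follows again. Hence $2^{-\alpha h(k)}a(p,s_k)\leq2^{-\alpha|k-k'|/2}a(p,s_{k'})$. So the sum in (b) is at most $\sum_{i\in\bZ}2^{-\alpha|i|/2}$ times the total weight of the bad scales, and Lemma \ref{badweight} applies.
\end{proof}

To a scale $(p,k)$ we attach the region
\[
Q(p,k):=\{x\in M\mid d(x,P)\geq2s_k,\ d(x,p)<5s_k\}.
\]
On it we can improve the second inequality of \eqref{crude}.

\begin{lem}\label{gain}
Let $x\in Q(p,k)$, and suppose that $x=\gamma_\xi(t)$ with $t<\ell(\xi)$ in polar coordinates at $p$. Then
\[
\Psi_{M^\circ}(x)\leq\frac{C}{t^4}\Big(2^{-\alpha h(p,k)}+\frac{t}{\ell(\xi)}\Big)\,dV .
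\]
\end{lem}

\begin{proof}
Put $h:=h(p,k)$, $\rho:=d(p,\cdot)$ and
\[
L:=\min\{2^{\alpha h},\ \ell(\xi)/(2t)\}.
\]
It suffices to show that $\Psi_{M^\circ}(x)\leq CL^{-1}t^{-4}dV$. Since $\delta(x)\geq s_k>t/5$, this follows from \eqref{crude} when $L$ is below an absolute constant. So we may assume that $L$ is large, and hence that $h$ is large.

Let $y:=\gamma_\xi(Lt)$ and $R:=(L-\frac12)t$. The geodesic is minimizing up to $y$, so $\rho(y)=Lt$. By the triangle inequality,
\[
\overline{B(y,R)}\subset\{t/2\leq\rho\leq2Lt\}\subset\{s_k\leq\rho\leq10Ls_k\}.
\]
The last set is covered by the shells $\{s_l/2\leq\rho\leq s_l\}$ with $k-\alpha h-5\leq l\leq k$. As $h$ is large, $\alpha h+5\leq h/2$. So each such $(p,l)$ is a good scale of depth at least $h/2$. By Lemma \ref{depth}(a), the ball $B(y,R)$ has compact closure in $M^\circ$, and on it $u\leq2t^{-1}2^{-h/(2m)}$. Since $2^{-h/m}\leq L^{-12}$, we obtain
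\[
R^2|\Rm|\leq CL^2\,2^{-h/m}\leq CL^{-10}\qquad\textrm{on }B(y,R).
\]
Now $d(x,y)=(L-1)t=(1-\tau)R$ with $\tau:=1/(2L-1)$. For large $L$ we have $CL^{-10}\leq c_0\tau^9$. Lemma \ref{bigball} therefore gives
\[
\Psi_{M^\circ}(x)\leq C\tau^{-3}R^{-4}dV\leq CL^{-1}t^{-4}dV.\qedhere
\]
\end{proof}

\begin{prop}\label{energybound}
We have $|M|\leq\Vol(M^\circ)\leq C\cE$.
\end{prop}

\begin{proof}
The first inequality is Lemma \ref{schwarz} with $Z=\emptyset$. By \eqref{crude}, the set $\{d(\cdot,P)\geq2\}$ contributes at most $C|M|\leq C\cE$ to $\Vol(M^\circ)$.

If $0<d(x,P)<2$, then $2s_k\leq d(x,P)<4s_k$ for some $k\geq1$. Some $p\in P_k$ satisfies $d(x,p)<5s_k$, so $x\in Q(p,k)$. It remains to sum the integrals over these regions. On $Q(p,k)$ we have $2s_k\leq t<5s_k$ and $\sinh^3t\leq Ct^3$. Thus Lemma \ref{gain} yields
\[
\int_{Q(p,k)}\Psi_{M^\circ}\leq C\,2^{-\alpha h(p,k)}a(p,s_k)+C\int\!\!\int_{2s_k}^{5s_k}\frac{\mathbf 1_{\{t<\ell(\xi)\}}}{\ell(\xi)}\,dt\,d\xi .
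\]
By Lemma \ref{depth}(b), the first terms add up to at most $C\cE$. Each $t>0$ lies in at most two of the intervals $[2s_k,5s_k]$. So for fixed $p$ and $\xi$, the inner integrals in the second terms add up to at most $2$. Hence the second terms add up to at most $C\#P\leq C\cE$.
\end{proof}

\section{Proofs}\label{proofs}

\begin{emp}[\textit{Proof of Theorem \ref{main}}]
Let $M$ be the canonical model of $X$. Its singularities are rational double points, and $M^\circ$ is the complement in $X$ of the $(-2)$-curves. By the Aubin--Yau theorem, in the orbifold form proved by R.~Kobayashi \cite{kob85}, $M$ carries a K\"ahler orbifold metric with $\Ric=-3g$. Its K\"ahler class is $\frac{2\pi}{3}c_1(K_M)$, so $|M|=\frac{2\pi^2}{9}K_X^2$.

We first prove the lower bound, in the stronger form
\begin{equation}\label{lower}
dV\leq\widetilde\Psi_X\leq\Psi_X\qquad\textrm{on }M^\circ .
\end{equation}
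Let $f:\bB\dashrightarrow X$ be meromorphic and locally biholomorphic at $0$, with $f(0)\in M^\circ$. There is a closed analytic set $Z\not\ni0$ outside which $f$ is a holomorphic map to $M^\circ$. Choose $\nu$ and sections $\sigma_i$ generating $\nu K_M$. Then $dV$ is a bounded multiple of $(\sum|\sigma_i|^2)^{1/\nu}$. The $\sigma_i$ are pluricanonical forms on $X$, and their pullbacks extend holomorphically to $\bB$ because the indeterminacy set of $f$ has codimension $2$. Thus $f^*dV$ is locally bounded, and Lemma \ref{schwarz} gives \eqref{lower}.

For the upper bound we estimate $\cE$. Let $W^+$ be the self-dual Weyl tensor. The orbifold Gauss--Bonnet formula gives
\begin{equation}\label{gaussbonnet}
\int_Mu^4\,dV\leq\int_M\big(|W^+|^2+|W|^2+6\big)\,dV=8\pi^2e_{\mathrm{orb}}(M).
\end{equation}
If $p\in S$ has local group $\Gamma_p$ and $n_p\geq1$ exceptional curves lie over it, then
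\[
e_{\mathrm{orb}}(M)=c_2(X)-\sum_{p\in S}\Big(n_p+1-\frac1{\#\Gamma_p}\Big)\leq c_2(X)-\#S .
\]
Hence $\cE\leq8\pi^2c_2(X)$. Noether's inequality gives $c_2(X)\leq5K_X^2+36\leq41K_X^2$. Since $\Psi_X\leq\Psi_{M^\circ}$ on $M^\circ$ and $X\setminus M^\circ$ has measure zero, Proposition \ref{energybound} shows that
\[
\Vol(X)\leq\Vol(M^\circ)\leq CK_X^2 .
\]
This proves the theorem.
\qed
\end{emp}

Proposition \ref{energybound} also applies to open surfaces. We write $e$ for the topological Euler number.

\begin{thm}\label{open}
Let $D$ be a simple normal crossing divisor on a smooth projective surface $X$ with $K_X+D$ ample. Then
\[
\frac{2\pi^2}{9}(K_X+D)^2\leq\Vol(X\setminus D)\leq C\,e(X\setminus D).
\]
In particular, if $D\subset\bP^2$ is a simple normal crossing curve of degree $d\geq4$, then $\Vol(\bP^2\setminus D)$ lies between two absolute positive multiples of $(d-3)^2$.
\end{thm}

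\begin{proof}
By \cite{kob84}, $M:=X\setminus D$ has a complete K\"ahler metric with $\Ric=-3g$ and bounded curvature, whose Chern forms compute the logarithmic Chern numbers $(K_X+D)^2$ and $e(X\setminus D)$. So $|M|=\frac{2\pi^2}{9}(K_X+D)^2$, and $\cE\leq8\pi^2e(X\setminus D)$ as in \eqref{gaussbonnet}. Now apply Proposition \ref{energybound}. For plane curves we have $e(\bP^2\setminus D)\leq d^2-3d+3\leq7(d-3)^2$.
\end{proof}

\begin{emp}[\textit{Proof of Theorem \ref{main2}}]
For (a), note that a birational map identifies the forms $\widetilde\Psi$ on the open sets where it is an isomorphism. So both $\widetilde{\Vol}(X)$ and $\vol(K_X)$ are birational invariants, and we may assume that $X$ is minimal. If $X$ is not of general type, both vanish by \cite{gg79,mm83}. Otherwise $\vol(K_X)=K_X^2$, and the claim follows from \eqref{lower} and Theorem \ref{main}.

The argument for (b) is a compact variant of the unavoidable sets of Rosay and Rudin \cite{rr88}. Fix a smooth volume form $\mu$ on $X$ and finite sets $Z_1\subset Z_2\subset\cdots$ with dense union. Let $\pi_\nu:X_\nu\to X$ be the blow-up at $Z_\nu$. Given $A>0$, we claim that $\Psi_{X_\nu}\geq A\,\pi_\nu^*\mu$ for all large $\nu$. This implies (b).

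If the claim fails, then for infinitely many $\nu$ there is a holomorphic map $f_\nu:\bB\to X_\nu$ such that $g_\nu:=\pi_\nu\circ f_\nu$ satisfies $g_\nu^*\mu\geq A^{-1}\beta$ at $0$. Since $X$ is compact and hyperbolic, a subsequence of $(g_\nu)$ converges locally uniformly to a map $g$, and $dg(0)$ is invertible. Hence there are a neighborhood $U$ of $0$ and a non-empty open set $V\subset X$ such that, for large $\nu$ in the subsequence, $g_\nu|_U$ is injective and $V\subset g_\nu(U)$. Then $f_\nu\circ(g_\nu|_U)^{-1}$ is a holomorphic section of $\pi_\nu$ over $V$. This is impossible as soon as $V$ meets $Z_\nu$.
\qed
\end{emp}

\begin{rem}
\begin{enumerate}[label=(\alph*)]
\item Theorem \ref{main} and \eqref{lower} show that, for every $A\geq1$, we have $dV\leq\Psi_X\leq A\,dV$ outside a set carrying at most a fraction $C/A$ of the K\"ahler--Einstein volume. We do not know whether $\Psi_X\leq C\,dV$ holds at every point of $M^\circ$.
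\item Our constant $C$ depends on those of Theorem \ref{cheegertian}, and we have not made it explicit. Products of curves show that $C\geq\pi^2/2$.
\item Question \ref{question} remains open for $n\geq3$. Our proof uses that $\int|\Rm|^2dV$ is scale invariant and that the curvature concentrates at finitely many points, and both facts are special to surfaces. A positive answer in dimension $n$ would imply that $\Vol(X)=0$ for every projective Calabi--Yau $n$-fold.
\end{enumerate}
\end{rem}

\begin{thebibliography}{BKN89}

\bibitem[Ban90]{ban90} Shigetoshi Bando: {\it Bubbling out of Einstein manifolds}. Tohoku Math. J. (2) 42 (1990), 205--216.

\bibitem[BKN89]{bkn89} Shigetoshi Bando, Atsushi Kasue and Hiraku Nakajima: {\it On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}. Invent. Math. 97 (1989), 313--349.

\bibitem[Bor93]{bor93} Joseph Borzellino: {\it Orbifolds of maximal diameter}. Indiana Univ. Math. J. 42 (1993), 37--53.

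\bibitem[CN15]{cn15} Jeff Cheeger and Aaron Naber: {\it Regularity of Einstein manifolds and the codimension $4$ conjecture}. Ann. of Math. (2) 182 (2015), 1093--1165.

\bibitem[CT06]{ct06} Jeff Cheeger and Gang Tian: {\it Curvature and injectivity radius estimates for Einstein $4$-manifolds}. J. Amer. Math. Soc. 19 (2006), 487--525.

\bibitem[CY75]{cy75} Shiu-Yuen Cheng and Shing-Tung Yau: {\it Differential equations on Riemannian manifolds and their geometric applications}. Comm. Pure Appl. Math. 28 (1975), 333--354.

\bibitem[Dem12]{dem} Jean-Pierre Demailly: {\it Complex analytic and differential geometry}. Online book, Institut Fourier, 2012.

\bibitem[DLS94]{dls94} Jean-Pierre Demailly, L\'aszl\'o Lempert and Bernard Shiffman: {\it Algebraic approximations of holomorphic maps from Stein domains to projective manifolds}. Duke Math. J. 76 (1994), 333--363.

\bibitem[Eis70]{eis70} Donald Eisenman: {\it Intrinsic measures on complex manifolds and holomorphic mappings}. Mem. Amer. Math. Soc. 96, 1970.

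\bibitem[GG79]{gg79} Mark Green and Phillip Griffiths: {\it Two applications of algebraic geometry to entire holomorphic mappings}. The Chern Symposium 1979, 41--74, Springer, 1980.

\bibitem[GL99]{gl99} Matthew Gursky and Claude LeBrun: {\it On Einstein manifolds of positive sectional curvature}. Ann. Global Anal. Geom. 17 (1999), 315--328.

\bibitem[Kob84]{kob84} Ryoichi Kobayashi: {\it K\"ahler--Einstein metric on an open algebraic manifold}. Osaka J. Math. 21 (1984), 399--418.

\bibitem[Kob85]{kob85} Ryoichi Kobayashi: {\it Einstein--K\"ahler $V$-metrics on open Satake $V$-surfaces with isolated quotient singularities}. Math. Ann. 272 (1985), 385--398.

\bibitem[Kob98]{kob98} Shoshichi Kobayashi: {\it Hyperbolic complex spaces}. Grundlehren Math. Wiss. 318, Springer, 1998.

\bibitem[LS84]{ls84} Peter Li and Richard Schoen: {\it $L^p$ and mean value properties of subharmonic functions on Riemannian manifolds}. Acta Math. 153 (1984), 279--301.

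\bibitem[MM83]{mm83} Shigefumi Mori and Shigeru Mukai: {\it The uniruledness of the moduli space of curves of genus $11$}. Lecture Notes in Math. 1016, 334--353, Springer, 1983.

\bibitem[Pre26]{oka26} {\it The Oka locus, the Kobayashi--Eisenman pseudovolume and holomorphic dominability}. Preprint, 2026, \href{https://arxiv.org/abs/2612.19985}{\textsf{arXiv:2612.19985}}.

\bibitem[RR88]{rr88} Jean-Pierre Rosay and Walter Rudin: {\it Holomorphic maps from $\bC^n$ to $\bC^n$}. Trans. Amer. Math. Soc. 310 (1988), 47--86.

\bibitem[Son21]{son21} Antoine Song: {\it Essential minimal volume of Einstein $4$-manifolds}. Preprint, 2021, \href{https://arxiv.org/abs/2103.05659}{\textsf{arXiv:2103.05659}}.

\bibitem[TY90]{ty90} Gang Tian and Shing-Tung Yau: {\it Complete K\"ahler manifolds with zero Ricci curvature. I}. J. Amer. Math. Soc. 3 (1990), 579--609.

\bibitem[Voi04]{voi04} Claire Voisin: {\it Intrinsic pseudo-volume forms and $K$-correspondences}. The Fano Conference, 761--792, Univ. Torino, 2004.

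\bibitem[Yau75]{yau75} Shing-Tung Yau: {\it Intrinsic measures of compact complex manifolds}. Math. Ann. 212 (1975), 317--329.

\end{thebibliography}
\end{document}
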